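\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[a4paper,top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{enumitem}
\setenumerate[1]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\op}{\operatorname}
\newcommand{\acts}{\curvearrowright}
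\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ssubset}{\subset\joinrel\subset}
\newcommand{\cc}{\simeq_{\mathrm{cc}}}
\newcommand{\QT}{\mathrm{QT}}

\title{Equivariant $\JS$-stability for amenable group actions on arbitrary separable $\JS$-stable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract.}
Let $A$ be a separable $\JS$-stable $C^*$-algebra. We prove that every cocycle action of a countable discrete amenable group on $A$ absorbs the trivial action on the Jiang--Su algebra. We do not assume that $A$ is simple, nuclear or unital, and we assume nothing about its traces. This confirms a conjecture of Szab\'o in a stronger form, and shows that crossed products by countable amenable groups preserve $\JS$-stability. The same conclusion holds for amenable actions of exact groups, and hence for all amenable actions of countable discrete groups when $A$ is unital.

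\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Tensorial absorption of the Jiang--Su algebra $\JS$ is the regularity condition under which simple nuclear $C^*$-algebras have been classified. Its dynamical counterpart asks that an action $\alpha\colon G\acts A$ be cocycle conjugate to $\alpha\otimes\op{id}_\JS$, in which case $\alpha$ is called \emph{equivariantly $\JS$-stable}. The usual invariants do not separate $\alpha$ from $\alpha\otimes\op{id}_\JS$, so this property delimits the actions that one can hope to classify. Szab\'o conjectured that it is automatic when $G$ is countable and amenable and $A$ is separable, simple, nuclear and $\JS$-stable \cite[Conjecture A]{SzaboSI}.

For traceless $A$ the conjecture follows from \cite{SzaboKP}. In the presence of traces it was first verified under restrictions on the trace space, by Matui--Sato \cite{MS1,MS2}, Szab\'o \cite{SzaboSI} and Gardella--Hirshberg--Vaccaro \cite{GHV}. Wouters \cite[Theorem A]{Wouters} proved it for single automorphisms of algebraically simple algebras whose traces form a Bauer simplex with finite-dimensional boundary. Szab\'o--Wouters \cite{SWGamma} then reduced the case of a compact trace simplex to equivariant uniform property Gamma. A recent preprint of OpenAI \cite{OAI} proves the conjecture for unital stably finite $A$, and Gardella \cite{Gardella} extended this to amenable actions of arbitrary countable groups on unital, simple, nuclear $A$. To our knowledge these are the strongest results so far. They leave open the non-unital case of the conjecture, which includes the stably projectionless algebras and the trace-scaling actions.

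These results all pass from a tracial statement to a statement in norm by means of equivariant property (SI), whose proof relies on simplicity and nuclearity. Without these hypotheses, Gardella obtains invariant central matrix algebras in the uniform tracial ultrapower of a unital algebra \cite[Theorem B]{Gardella}. For von Neumann algebras, on the other hand, every amenable action on a McDuff algebra with separable predual is equivariantly McDuff \cite{SWMcDuff}. Our main result says that the $C^*$-algebraic statement needs no structural hypotheses either.

\begin{theoremintro}\label{thm:A}
Let $A$ be a separable $\JS$-stable $C^*$-algebra and $G$ a countable discrete amenable group. Then every cocycle action $(\alpha,u)\colon G\acts A$ is cocycle conjugate to $(\alpha\otimes\op{id}_\JS,u\otimes1)$.
\end{theoremintro}

Neither amenability nor discreteness can be dropped. If $G$ is not amenable, its Bernoulli shift on $\JS$ is not equivariantly $\JS$-stable \cite{GL}. The dual action of $\T$ on an irrational rotation algebra is not equivariantly $\JS$-stable either, since its crossed product is $C(\T)\otimes\mathbb K$. Amenability of the group can, however, be weakened to amenability of the action.

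\begin{theoremintro}\label{thm:B}
Let $\alpha\colon G\acts A$ be an amenable action of a countable discrete group on a separable $\JS$-stable $C^*$-algebra. If $A$ is unital or $G$ is exact, then $\alpha\cc\alpha\otimes\op{id}_\JS$.
\end{theoremintro}

This removes simplicity and nuclearity from \cite[Theorem A]{Gardella}. We do not settle the remaining case, that of a non-exact group acting amenably on a non-unital algebra.

\begin{corollaryintro}\label{cor:C}
In the setting of Theorem \ref{thm:A} or \ref{thm:B}, the (twisted) crossed product of $A$ by $G$ is $\JS$-stable. If a finite group acts on a separable $\JS$-stable $C^*$-algebra, then the fixed point algebra is $\JS$-stable.
\end{corollaryintro}

The proof uses only one feature of $A$: its central sequence algebra contains a copy of $\JS$ and has room for infinitely many commuting copies of any separable subsystem. We may therefore work in an infinite tensor power. There we follow the outline of Matui--Sato \cite{MS0}, first finding an invariant order zero map from $M_2$ with a small defect, and then moving the defect into a corner of this map. Two obstacles have to be overcome.

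The first is that property (SI) is unavailable. We replace it by an averaging lemma, Lemma \ref{lem:fock}, which is the main new tool of the paper. Suppose that $s$ moves an invariant element into an orthogonal one. Applying $s$ in $n$ out of $N$ tensor factors imitates the creation of $n$ bosons. For large $N$ the inner products between the translates of this operator become the $n$-th powers of the entries of a matrix over a \emph{commutative} algebra. Averaging over $n$ at many scales brings this matrix close, at most scales, to the indicator function of an equivalence relation. It can then be combined with F\o lner weights without cancellation. The outcome is an operator which is approximately invariant in norm and does the same job as $s$ on the tensor power.

The second obstacle is that comparison in non-exact algebras is governed by quasitraces, which according to \cite{OAIqt} need not be traces. We show that they become traces when averaged over many commuting copies, and arrange the construction so that this suffices.

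Several ideas are borrowed. The use of Gaussian sums over commuting copies to produce invariant projections is due to \cite{OAI}; see the account in \cite{Gardella}. Making the amenability weights central is an idea of \cite{Gardella}. Merging commuting order zero maps goes back to \cite{HWZ} and is central to \cite{Wouters}; we implement it with the Jordan--Wigner transformation. Our proofs do not rely on any statement from \cite{OAI,Gardella,OAIqt}.

After the preliminaries, Section \ref{sec:reduction} reduces the problem to tensor powers, and Section \ref{sec:JW} treats systems of commuting square-zero elements. The averaging lemma is proved in Section \ref{sec:fock}. Section \ref{sec:mcduff} solves the problem modulo quasitraces, and Section \ref{sec:main} completes the proofs.

\section{Preliminaries}

\begin{notation}
We fix the following conventions.
\begin{itemize}[itemsep=2pt]
\item $\omega$ is a free ultrafilter on $\N$, and $D_\omega$ is the norm ultrapower of $D$. A \emph{diagonal argument} is an application of Kirchberg's $\e$-test \cite[Lemma A.1]{Kirchberg}.
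\item $G$ is a countable discrete group, and $K\ssubset G$ means that $K$ is a finite subset. A \emph{$G$-algebra} is a $C^*$-algebra $D$ with an action of $G$, always written $\alpha$. Its fixed point algebra is $D^G$, and $\delta_g(x)=\alpha_g(x)-x$.
\item $H(x)=x^*x+xx^*$. If $x^2=0$, we call $x$ \emph{square-zero}; then $H(x)$ commutes with $x$. Square-zero contractions correspond to c.p.c.\ order zero maps $\phi$ on $M_2$, with $\phi(e_{11})=xx^*$ and $\phi(1)=H(x)$. They lift from quotients \cite{Loring}.
\end{itemize}
\end{notation}

\begin{definition}
For a separable $C^*$-algebra $A$, Kirchberg's central sequence algebra is the unital $C^*$-algebra $F_\omega(A)=(A_\omega\cap A')/(A_\omega\cap A^\perp)$. Automorphisms implemented by multipliers act trivially on it, so every cocycle action on $A$ makes $F_\omega(A)$ a $G$-algebra.

An action $\alpha\colon G\acts A$ is \emph{amenable} if there are finitely supported $\xi_n$ in the unit ball of the Hilbert module $\ell^2(G,A)$ such that
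\[
\|\langle\xi_n,\xi_n\rangle a-a\|\to0,\qquad\|\xi_na-a\xi_n\|\to0,\qquad\|(\tilde\alpha_g(\xi_n)-\xi_n)a\|\to0
\]
for all $a\in A$ and $g\in G$, where $\tilde\alpha_g(\xi)(h)=\alpha_g(\xi(g^{-1}h))$; see \cite[Theorem 3.2]{OS}.
\end{definition}

For a unital $C^*$-algebra $D$, let $\QT(D)$ be the possibly empty set of normalized $2$-quasitraces, which we simply call quasitraces. The dimension function of $\sigma\in\QT(D)$ is $d_\sigma(x)=\lim_n\sigma(x^{1/n})$. We use the following facts; see \cite{BH,Haagerup} for the first three.
\begin{enumerate}[label=(Q\arabic*),itemsep=2pt]
\item A quasitrace $\sigma$ is order preserving and norm continuous, and it restricts to a state on every unital commutative $C^*$-subalgebra. It satisfies $\sigma(x^*x)=\sigma(xx^*)$ and $\sigma(a+b)\le2\sigma(a)+2\sigma(b)$ for $a,b\geq0$. The function $d_\sigma$ is subadditive, and additive on orthogonal elements.
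\item A quasitrace descends to the quotient by any closed ideal on which it vanishes. In particular, a sequence in $\QT(D)$ defines a \emph{limit quasitrace} on $D_\omega$.
\item The only quasitrace on $\JS$ is its trace $\tau_\JS$.
\item\label{Q:comp} Suppose that $D$ is $\JS$-stable, that $x,y\in D_+$ with $y$ full, and that $d_\sigma(x)\le\frac12d_\sigma(y)$ for all $\sigma\in\QT(D)$. Then $x$ is Cuntz subequivalent to $y$, by \cite[Theorem 4.5]{Rordam} and \cite[Theorem 4.4, Proposition 6.2]{ERS}. Hence, for every continuous $f\colon[0,\infty)\to[0,1]$ vanishing near $0$, there is $s\in\overline{yDx}$ with $s^*s=f(x)$.
\end{enumerate}

\begin{definition}
Put $\|x\|_q=\sup_{\sigma\in\QT(D)}\sigma(x^*x)^{1/2}$, read as $0$ if $\QT(D)=\emptyset$. By (Q1),
\begin{equation}\label{eq:quasinorm}
\|x^*\|_q=\|x\|_q,\qquad\|axb\|_q\le\|a\|\|x\|_q\|b\|,\qquad\|x+y\|_q\le2\|x\|_q+2\|y\|_q,
\end{equation}
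and unital $*$-homomorphisms do not increase $\|\cdot\|_q$. We define
\[
J_D=\{(x_n)_n\in D_\omega:\lim_{n\to\omega}\|x_n\|_q=0\}\qquad\text{and}\qquad D^\omega=D_\omega/J_D.
\]
By (Q2), if $(x_n)_n$ represents an element $x$ of $D_\omega$ or of $D^\omega$, then
\begin{equation}\label{eq:coordinates}
\lim_{n\to\omega}\|x_n\|_q\le\|x\|_q.
\end{equation}
\end{definition}

\begin{definition}
Let $D$ be a unital $G$-algebra, $K\ssubset G$ and $\e>0$. A \emph{$(K,\e)$-weight} is a finitely supported family $\mu=(\mu_g)_{g\in G}$ of positive central elements of $D$ with
\[
\sum_g\mu_g=1\qquad\text{and}\qquad\sum_g|(k\mu)_g-\mu_g|\le\e\quad(k\in K),
\]
where $(k\mu)_g=\alpha_k(\mu_{k^{-1}g})$. We say that $D$ \emph{has central weights} if such a family exists for all $K$ and $\e$. For amenable $G$, F\o lner sets provide scalar weights.

We call $D$ \emph{admissible} if it has central weights and is equipped with unital equivariant endomorphisms $x\mapsto x^{(i)}$, $i\geq1$, with pairwise commuting ranges. For finite $S\subset\N$ we then write
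\[
x^S=\prod_{i\in S}x^{(i)},\qquad x^{\otimes N}=x^{\{1,\dots,N\}},\qquad m_N(x)=\frac1N\sum_{i=1}^Nx^{(i)}.
\]
\end{definition}

If $D$ is admissible, so are $D_\omega$ and $D^\omega$. In any admissible algebra,
\begin{equation}\label{eq:meanfield}
\|[m_N(x),m_N(y)]\|\le2\|x\|\|y\|/N.
\end{equation}

\section{Reducing equivariant $\JS$-stability to tensor powers}\label{sec:reduction}

For a unital $G$-algebra $P$, let $P^{\otimes\infty}$ be the infinite maximal tensor power with the diagonal action. The technical result of the paper is the following.

\begin{theorem}\label{thm:technical}
Let $P$ be a separable unital $G$-algebra which has central weights and contains a unital, not necessarily invariant, copy of $\JS$. Put $D=P^{\otimes\infty}$. Then there are contractions $b,v\in(D_\omega)^G$ such that
\begin{equation}\label{eq:RW}
b^2=0,\qquad v^*v=1-H(b),\qquad bb^*v=v.
\end{equation}
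\end{theorem}

This algebra $D$ is admissible: take the endomorphisms induced by injections $\N\to\N$ with disjoint ranges. It is also $\JS$-stable, because the copies of $\JS$ in distant tensor factors are approximately central \cite[Theorem 2.2]{TW}.

\begin{prop}\label{prop:reduction}
Let $A$ be a separable $\JS$-stable $C^*$-algebra. Consider either a cocycle action of an amenable group $G$ on $A$, or an amenable action of an exact group $G$ on $A$. If Theorem \ref{thm:technical} holds for $G$, then this action is equivariantly $\JS$-stable.
\end{prop}

\begin{proof}
Write $B=F_\omega(A)$. We use three standard facts.
\begin{enumerate}[label=(F\arabic*),itemsep=2pt]
\item If $C,C_1\subset B$ are separable unital invariant subalgebras, then there is a unital equivariant $*$-homomorphism $C\to B\cap C_1'$. This is obtained by reindexing representing sequences; cf.\ \cite[Corollary 1.13]{Kirchberg}. Iterating gives a unital equivariant $*$-homomorphism $C^{\otimes\infty}\to B$.
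\item Consider countably many norm bounds on $*$-polynomials in the translates of countably many unknown contractions. If every finite subset of these bounds can be met in $B$ up to an arbitrarily small error, then all can be met exactly. This is a diagonal argument.
\item $B$ contains $\JS$ unitally, and the cocycle action is equivariantly $\JS$-stable if and only if $B^G$ does \cite[Theorem 3.7, Corollary 3.8]{SzaboSSA}.
\end{enumerate}

We first find a separable, unital, commutative, invariant subalgebra $C_0\subset B$ with central weights. If $G$ is amenable, take the scalars. Otherwise, with $\xi_n$ as in the definition of amenability, the formula $\Phi(f)=(\langle\xi_n,f\xi_n\rangle)_n$ defines an equivariant u.c.p.\ map $\ell^\infty(G)\to B$. Since $G$ is exact, $\ell^\infty(G)$ has central weights \cite{Ozawa}. Choose finite sets $K_j$ increasing to $G$, and let $\mu^j$ be the image under $\Phi$ of a $(K_j,1/j)$-weight. Then
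\begin{equation}\label{eq:signs}
\mu^j_g\geq0,\qquad\sum_g\mu^j_g=1,\qquad\Big\|\sum_g\epsilon_g\big((k\mu^j)_g-\mu^j_g\big)\Big\|\le\frac1j
\end{equation}
for $k\in K_j$ and all choices of signs $\epsilon_g$. Using (F1), average these families over $N$ commuting copies. This preserves their supports and \eqref{eq:signs}, and by \eqref{eq:meanfield} all translates of all the averages commute up to $2/N$. By (F2) we may therefore assume that all $\alpha_h(\mu^j_g)$ commute. They generate the required algebra $C_0$, in which \eqref{eq:signs} says that $\mu^j$ is a $(K_j,1/j)$-weight.

By (F1) and (F3), some separable unital invariant subalgebra of $B\cap C_0'$ contains $\JS$ unitally. Together with $C_0$ it generates a $G$-algebra $P$ as in Theorem \ref{thm:technical}, and (F1) maps $P^{\otimes\infty}$ unitally and equivariantly into $B$. Thus \eqref{eq:RW} has approximately invariant approximate solutions in $B$. By (F2) it has an exact solution in $B^G$.

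By \cite[Proposition 5.1]{RW}, such a solution yields a unital $*$-homomorphism from the dimension drop algebra $Z_{2,3}$ to $B^G$. By (F1) we obtain one from $Z_{2,3}^{\otimes\infty}$. The infinite tensor power of a separable unital subhomogeneous algebra without characters is $\JS$-stable \cite[Theorem 1.1]{DT}. Hence $B^G$ contains $\JS$ unitally, and (F3) applies.
\end{proof}

\section{Systems of commuting square-zero elements}\label{sec:JW}

We start with the Jordan--Wigner transformation.

\begin{lemma}\label{lem:JW}
Let $x_1,\dots,x_N$ be square-zero elements and $U_1,\dots,U_N$ unitaries with $U_ix_i=-x_iU_i$. Suppose that the algebras $C^*(x_i,U_i)$ commute pairwise. Then $c=\sum_iU_1\cdots U_{i-1}x_i$ satisfies $c^2=0$ and $H(c)=\sum_iH(x_i)$.
\end{lemma}

\begin{proof}
Put $c_i=U_1\cdots U_{i-1}x_i$, so that $c_i^2=0$ and $H(c_i)=H(x_i)$. The unitary $U_i$ anticommutes with $x_i^*$ as well as with $x_i$. For $i<j$ it follows that $c_j$ anticommutes with both $c_i$ and $c_i^*$. Hence all cross terms in $c^2$ and $H(c)$ cancel.
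\end{proof}

For the rest of the paper, fix a continuous function $\psi\colon[0,1]\to[0,1]$ with $\psi=0$ on $[0,\frac14]$ and $\psi=1$ on $[\frac12,1]$.

\begin{lemma}\label{lem:join}
Let $a_1,\dots,a_N$ be square-zero contractions in a unital $C^*$-algebra which generate pairwise commuting subalgebras. Put $h_i=H(a_i)$ and $M=\max_ih_i$. There is a square-zero contraction $b=a_1\star\dots\star a_N$ in $C^*(1,a_1,\dots,a_N)$, natural with respect to unital $*$-homomorphisms, such that:
\begin{enumerate}
\item $M$ commutes with $b$, and $H(b)=\psi(M)$;
\item if $\emptyset\neq S\subset\{1,\dots,N\}$, and $x$ satisfies $a_ia_i^*x=x$ for $i\in S$ and $(h_i-\frac78)_+x=0$ for $i\notin S$, then $bb^*x=x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $h_i$ are central in $C^*(1,a_1,\dots,a_N)$. Define continuous functions of them by
\[
r_i=(h_i-M+\tfrac18)_+,\qquad t_i=\psi(M)\frac{r_i}{\sum_jr_j};
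\]
the denominator is at least $\frac18$. The function $t_i$ vanishes where $h_i\le\frac18$, so $x_i=(t_i/h_i)^{1/2}a_i$ is well defined and $H(x_i)=t_i$. Let $f(t)=\min(8t,1)$ and $U_i=\exp(\ii\pi f(a_ia_i^*))$. Then $x_iU_i=x_i$ and $U_ix_i=-x_i$. Lemma \ref{lem:JW} shows that $b=\sum_iU_1\cdots U_{i-1}x_i$ is square-zero with $H(b)=\sum_it_i=\psi(M)$.

Let $x$ be as in (2). For $i\in S$ we have $a_ix=0$ and $h_ix=x$, so $Mx=x$. For $i\notin S$, the function $t_i$ vanishes on the set where $M=1$ and $h_i\le\frac78$, so $t_ix=0$. Thus $x_ix=0$ for every $i$. This gives $bx=0$ and $bb^*x=\psi(M)x=x$.
\end{proof}

\section{Averaging over commuting copies}\label{sec:fock}

\subsection{The averaging lemma}

\begin{notation}\label{not:fock}
Let $D$ be an admissible $G$-algebra, $1\in K\ssubset G$ and $0<\e<1$. Let $\mu$ be a $(K,\e)$-weight supported on $F\ssubset G$, and put $F'=KF$. Let $s\in D$ be a contraction whose translates $s_g=\alpha_g(s)$ satisfy
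\[
s_gs_h=0\qquad(g,h\in F').
\]
Let $\mathcal C_N$ be the $C^*$-algebra generated by the centre of $D$ and the elements $(s_g^*s_h)^{(i)}$ for $g,h\in F'$ and $i\le N$. Define the closed right ideal
\[
\mathcal I_N=\{E\in D:(s_g^*s_g)^{(i)}E=E\text{ for all }g\in F',\ i\le N\}.
\]
\end{notation}

We will use the following observation twice. If $y\in D$ satisfies $ys_g^*=0$ for all $g\in F'$, then
\begin{equation}\label{eq:vacuum}
y^{(i)}cE=0\qquad(c\in\mathcal C_N,\ E\in\mathcal I_N,\ i\le N).
\end{equation}
Indeed, let $c$ be a product of generators. If one of them comes from the $i$-th copy, then $y^{(i)}c=0$. Otherwise $c$ commutes with $y^{(i)}$, and $y^{(i)}E=(ys_g^*s_g)^{(i)}E=0$.

\begin{lemma}\label{lem:fock}
In the setting of Notation \ref{not:fock}, there are $N\in\N$ and $w\in D$ such that the following hold for all $k\in K$ and $E\in\mathcal I_N$:
\begin{enumerate}
\item $\alpha_k(w)$ is a finite sum of terms $s_g^Sc$ with $g\in F'$, $\emptyset\ne S\subset\{1,\dots,N\}$ and $c\in\mathcal C_N$;
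\item $(1-\e)E^*E\le E^*w^*wE\le(1+\e)E^*E$;
\item $E^*\delta_k(w)^*\delta_k(w)E\le2\e E^*E$.
\end{enumerate}
Moreover, there is a positive contraction $\Pi\in D$ with $\Pi E=E$ and $\Pi\alpha_k(w)=0$ for all such $k$ and $E$. In particular, $wE$ is square-zero if $E\in\mathcal I_N$ is self-adjoint.
\end{lemma}

\begin{proof}
The last assertion follows from (1) by taking $\Pi=(s_g^*s_g)^{\otimes N}$ for any $g\in F'$.

\emph{Step 1: a scalar estimate.} For probability vectors $\nu,\nu'$ on $F'$ and a complex matrix $\kappa$ indexed by $F'$, put
\[
c_g(\nu,\kappa)=\nu_g\Big(\nu_g+\sum_{h\ne g}\nu_h|\kappa(g,h)|^2\Big)^{-1/2},\qquad
Q(\nu,\nu',\kappa)=\sum_{g,h}c_g(\nu,\kappa)\,\kappa(g,h)\,c_h(\nu',\kappa),
\]
with $c_g=0$ when $\nu_g=0$. Since $0\le c_g\le\nu_g^{1/2}$, these functions are continuous. Let $\mathcal K$ be the compact set of positive semidefinite matrices with unit diagonal. For $\kappa\in\mathcal K$ we have $|Q|\le|F'|$.

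Suppose that $\kappa\in\mathcal K$ has entries in $\{0,1\}$. It is then the Gram matrix of unit vectors that are pairwise equal or orthogonal, so it is the indicator function of an equivalence relation. Summing over the equivalence classes $C$ gives
\[
Q(\nu,\nu',\kappa)=\sum_C\sqrt{\nu(C)\nu'(C)}\ \in\ I(\nu,\nu'):=\big[1-\tfrac12\|\nu-\nu'\|_1,\,1\big].
\]
By compactness there is $\eta\in(0,1)$ with the following property: if every entry of $\kappa\in\mathcal K$ is within $\eta$ of $\{0,1\}$, then $Q(\nu,\nu',\kappa)$ is within $\e/10$ of $I(\nu,\nu')$ for all $\nu,\nu'$.

Choose an integer $\Lambda>4/\eta^2$, and set
\[
L_r=\Lambda^r,\qquad\kappa_r(\zeta)=\frac1{L_r}\sum_{L_r<n\le2L_r}\zeta^n.
\]
For $|\zeta|\le1$ we have $|\kappa_r(\zeta)-1|\le2L_r|1-\zeta|$ and $L_r|1-\zeta||\kappa_r(\zeta)|\le2$. So $\kappa_r(\zeta)$ is within $\eta$ of $\{0,1\}$ unless $\eta/2<L_r|1-\zeta|<2/\eta$, and for a given $\zeta$ this happens for at most one $r$. By the Schur product theorem, applying $\kappa_r$ entrywise preserves $\mathcal K$. Choose $R$ with $|F'|^2(|F'|+1)/R<\e/10$. Then, for all $z\in\mathcal K$ and all $\nu,\nu'$,
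\begin{equation}\label{eq:scalar}
\bar Q(\nu,\nu',z):=\frac1R\sum_{r=1}^RQ(\nu,\nu',\kappa_r(z))\quad\text{is within $\e/5$ of }I(\nu,\nu'),
\end{equation}
because at most $|F'|^2$ of the indices $r$ are exceptional.

\emph{Step 2: the construction.} For $g,h\in F'$ put $z_N(g,h)=m_N(s_g^*s_h)$, and let $z(g,h)\in D_\omega$ be the class of this sequence in $N$. By \eqref{eq:meanfield}, these elements and the centre of $D$ generate a commutative $C^*$-algebra $C(Y)$. At each point of $Y$ the matrix $z$ is positive semidefinite with diagonal entries at most $1$, and each $k\mu$ with $k\in K$ is a probability vector on $F'$. On the zero set $Y_1$ of
\[
\Delta=\sum_{g\in F'}(1-z(g,g))\geq0
\]
the matrix $z$ takes values in $\mathcal K$.

For $g\in F$, the function $c_g(\mu,\kappa_r(z))\in C(Y)$ involves only $\mu$ and the entries of $z$ indexed by $F$. Represent it by a bounded sequence $(c_{r,g,N})_N$, where $c_{r,g,N}$ lies in the $C^*$-algebra generated by the centre and the $(s_h^*s_{h'})^{(i)}$ with $h,h'\in F$ and $i\le N$. For $k\in K$ we then have $\alpha_k(c_{r,g,N})\in\mathcal C_N$. Since $\alpha_k(z(h,h'))=z(kh,kh')$, these elements represent $c_{kg}(k\mu,\kappa_r(z))$. For $N\geq2L_R$ define
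\[
V_{N,n}(g)=\binom Nn^{-1/2}\sum_{|S|=n}s_g^S,\qquad
w_N=\sum_{r=1}^R\ \sum_{L_r<n\le2L_r}\ \sum_{g\in F}\frac{V_{N,n}(g)\,c_{r,g,N}}{\sqrt{RL_r}},
\]
where $S$ ranges over subsets of $\{1,\dots,N\}$. As $\alpha_k(V_{N,n}(g))=V_{N,n}(kg)$, each $w_N$ satisfies (1).

\emph{Step 3: the estimates.} Let $g,h\in F'$ and $x,x'\in\mathcal C_N\mathcal I_N$. If $i\in S\setminus S'$, then $(s_g^*)^{(i)}$ commutes with $s_h^{S'}$, and it annihilates $x'$ by \eqref{eq:vacuum} applied to $y=s_g^*$. Together with the adjoint statement, this gives $x^*(s_g^S)^*s_h^{S'}x'=0$ whenever $S\ne S'$. Hence $x^*V_{N,n}(g)^*V_{N,n'}(h)x'$ vanishes for $n\ne n'$, and for $n=n'$ it equals
\[
x^*m_{N,n}(s_g^*s_h)x',\qquad\text{where }m_{N,n}(y)=\binom Nn^{-1}\sum_{|S|=n}y^S.
\]
The intervals $(L_r,2L_r]$ are disjoint. For $k,l\in K$ and $E\in\mathcal I_N$ we therefore obtain
\[
E^*\alpha_k(w_N)^*\alpha_l(w_N)E=E^*X_N^{k,l}E,
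\]
where
\[
X_N^{k,l}=\sum_{r=1}^R\ \sum_{L_r<n\le2L_r}\ \sum_{g,h\in F}\frac{\alpha_k(c_{r,g,N})^*\,m_{N,n}(s_{kg}^*s_{lh})\,\alpha_l(c_{r,h,N})}{RL_r}.
\]
For a contraction $y$, counting tuples with a repeated index gives $\|m_{N,n}(y)-m_N(y)^n\|\le2n^2/N$. Thus $(X_N^{k,l})_N$ represents $X^{k,l}=\bar Q(k\mu,l\mu,z)\in C(Y)$. By \eqref{eq:scalar}, on $Y_1$ we have
\[
|X^{1,1}-1|\le\tfrac15\e,\qquad X^{k,k}+X^{1,1}-X^{k,1}-X^{1,k}\le\tfrac95\e.
\]
By compactness of $Y$ there is $\lambda>0$ such that these two functions are strictly less than $\e+\lambda\Delta$ and $2\e+\lambda\Delta$, respectively, on all of $Y$. Put $\Delta_N=\sum_{g\in F'}(1-z_N(g,g))$. For $\omega$-almost all $N$ and all $k\in K$, it follows that
\[
\pm(X_N^{1,1}-1)\le\e+\lambda\Delta_N,\qquad X_N^{k,k}+X_N^{1,1}-X_N^{k,1}-X_N^{1,k}\le2\e+\lambda\Delta_N.
\]
Since $\Delta_NE=0$ for $E\in\mathcal I_N$, compressing by $E$ proves (2) and (3) for $w=w_N$.
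\end{proof}

\subsection{Full square-zero elements}

From here on, $D=P^{\otimes\infty}$ is as in Theorem \ref{thm:technical}. The next lemma supplies input for Lemma \ref{lem:fock}.

\begin{lemma}\label{lem:small}
For every $\Gamma\ssubset G$ there are a positive element $p$ of norm one, lying in a unital copy of $\JS$ in $D$, and a contraction $s\in D_\omega$ such that
\[
s_gs_h=0\qquad\text{and}\qquad s_g^*s_g\,\alpha_h(p)=\alpha_h(p)\qquad(g,h\in\Gamma).
\]
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is symmetric and contains $1$. Choose orthogonal positive elements $a,b\in\JS\subset D$ of norm one with $2|\Gamma^2|\,d_{\tau_\JS}(a)\le d_{\tau_\JS}(b)$. Choose distinct indices $i(\gamma)$ for $\gamma\in\Gamma^4$, and put
\[
p=\prod_{\gamma\in\Gamma^4}\alpha_\gamma^{-1}(a)^{(i(\gamma))},\qquad y=\prod_{\gamma\in\Gamma^4}b^{(i(\gamma))},\qquad x=\sum_{\gamma\in\Gamma^2}\alpha_\gamma(p).
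\]
Each of $p$ and $y$ is an elementary tensor in a unital copy of $\JS^{\otimes|\Gamma^4|}\cong\JS$. Hence $\|p\|=1$, the element $y$ is full, and $d_\sigma(x)\le\frac12d_\sigma(y)$ for all $\sigma\in\QT(D)$ by (Q3). Looking at the copy with index $i(\gamma)$, we see that $\alpha_\gamma(p)y=0$ for $\gamma\in\Gamma^4$. So $x\alpha_\gamma(y)=0$ for $\gamma\in\Gamma^2$.

By \ref{Q:comp} there is a sequence of contractions in $\overline{yDx}$ whose absolute squares form an approximate unit for $\overline{xDx}$. Its class $s\in D_\omega$ satisfies $s\alpha_\gamma(s)=0$ and $s^*s\alpha_\gamma(p)=\alpha_\gamma(p)$ for $\gamma\in\Gamma^2$. Now take $\gamma=g^{-1}h$ and apply $\alpha_g$.
\end{proof}

\begin{remark}\label{rem:q}
Suppose that $F'\subset\Gamma$, and apply Lemma \ref{lem:fock} in $D_\omega$ to this $s$. Then $p^{\otimes N}$ is again a positive element of norm one in a unital copy of $\JS$, and $\alpha_g(p^{\otimes N})\in\mathcal I_N$ for all $g\in\Gamma$.
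\end{remark}

\begin{prop}\label{prop:full}
For every $K\ssubset G$ and $\e_0>0$ there is a square-zero contraction $a\in D$ such that $(H(a)-\frac12)_+$ is full and $\|\delta_k(a)\|<\e_0$ for $k\in K$.
\end{prop}

\begin{proof}
Assume that $K$ is symmetric and contains $1$. Let $0<\e\le1/20$, and choose a $(K,\e)$-weight and an integer $n>1/\e$. Apply Remark \ref{rem:q} with $\Gamma=F'\cup K^{n+1}$ to obtain $p$, $N$ and $w$.

Let $B_j\subset D$ be the hereditary subalgebra generated by $\{\alpha_g(p^{\otimes N}):g\in K^j\}$. Then $\alpha_k(B_j)\subset B_{j+1}$ for $k\in K$, and $B_{n+1}\subset\mathcal I_N$. From approximate units, choose inductively positive contractions $u_j\in B_j$ for $1\le j\le n+1$ with
\[
\|(1-u_j)p^{\otimes N}\|\le\e,\qquad\alpha_k(u_j)\le u_{j+1}+\e\quad(k\in K,\ j\le n).
\]
Put $E=\frac1n\sum_{j=1}^nu_j$. Then $\alpha_k(E)\le E+2\e$ for $k\in K$, and so $\|\delta_k(E)\|\le2\e$ by symmetry of $K$.

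The element $a=(1+\e)^{-1/2}wE\in D_\omega$ is a square-zero contraction. Both $\alpha_k(E)$ and $\delta_k(E)$ lie in $\mathcal I_N$, and
\begin{equation}\label{eq:leibniz}
\delta_k(wE)=\delta_k(w)\alpha_k(E)+w\delta_k(E).
\end{equation}
Hence $\|\delta_k(a)\|\le\sqrt{2\e}+2\e$, which is less than $\e_0$ for small $\e$.

Let $\pi$ be a non-zero quotient map of $D_\omega$. Since $\JS$ is simple, $\|\pi(p^{\otimes N})\|=1$. Thus $\|\pi(E)\|\geq1-\e$ and $\|\pi(a)\|^2\geq(1-\e)^3/(1+\e)>\frac12$. Lift $a$ to square-zero contractions $a_j\in D$. If $(H(a_j)-\frac12)_+$ vanished in a non-zero quotient of $D$ for $\omega$-almost all $j$, then the ultraproduct of these quotients would contradict the last inequality. So $\omega$-almost every $a_j$ is as required.
\end{proof}

\section{A McDuff property with respect to quasitraces}\label{sec:mcduff}

In this section we construct an invariant order zero map $M_2\to D_\omega$ which is unital modulo $J_D$.

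\subsection{Quasitraces and commuting copies}

Call a self-adjoint element $y$ \emph{odd} for a unitary $W$ if $WyW^*=-y$. In an admissible algebra, put $T_L(y)=L^{-1/2}\sum_{i=1}^Ly^{(i)}$.

\begin{lemma}\label{lem:qt}
Let $B$ be an admissible $G$-algebra, $x\in B_+$ and $0\le c\le C$.
\begin{enumerate}
\item If $c\le\sigma(x)\le C$ for all $\sigma\in\QT(B)$, then $c^{|S|}\le\sigma(x^S)\le C^{|S|}$ for all $\sigma\in\QT(B)$ and all finite $S$.
\item If $c\le\tau(x)\le C$ for all tracial states $\tau$ on $B$, and $\eta>0$, then for all large $L$ we have $c-\eta\le\sigma(m_L(x))\le C+\eta$ for all $\sigma\in\QT(B)$.
\item If $y$ is odd for $W$, then $T_L(y)$ is odd for $W^{\otimes L}$. For $\sigma\in\QT(B)$ and $t\in\R$,
\[
\sigma(T_L(y)^2)=\sigma(m_L(y^2)),\qquad\sigma\big(\exp(\ii tT_L(y))\big)=\sigma\big(\cos(tL^{-1/2}y)^{\otimes L}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $b\geq0$ commutes with the $i$-th copy of $B$, then $z\mapsto\sigma(z^{(i)}b)$ is $\sigma(b)$ times a quasitrace, or zero. Use induction on $|S|$.

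(2) Otherwise there are $L_n\to\infty$ and $\sigma_n\in\QT(B)$ violating the conclusion. Let $\sigma$ be the limit quasitrace on $B_\omega$, and put $m(z)=(m_{L_n}(z))_n$. By \eqref{eq:meanfield} the range of $m$ generates a commutative $C^*$-algebra, so $\tau=\sigma\circ m$ is a state on $B$. For $z\geq0$ the elements $z^{(i)}$ commute, and hence
\[
\tau(z)=\lim_{n\to\omega}\frac1{L_n}\sum_{i=1}^{L_n}\sigma_n(z^{(i)}).
\]
It follows that $\tau(z^*z)=\tau(zz^*)$ for all $z\in B$. So $\tau$ is a tracial state with $\tau(x)\notin[c,C]$, a contradiction.

(3) The restriction of $\sigma$ to the commutative algebra $C^*(1,y^{(1)},\dots,y^{(L)})$ is a state. Conjugating by the $W^{(i)}$ shows that the joint distribution of the $y^{(i)}$ is invariant under all changes of sign. Both formulas follow.
\end{proof}

\subsection{An invariant projection}

\begin{prop}\label{prop:gamma}
There are a projection $e\in(D^\omega)^G$ and a unitary $W\in D^\omega$ with $WeW^*=1-e$.
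\end{prop}

\begin{proof}
Fix $1\in K\ssubset G$.

\emph{Step 1.} We claim that for every $\e_0>0$ there are a self-adjoint $y\in D_\omega$ and a unitary for which all $\alpha_k(y)$ with $k\in K$ are odd, such that
\begin{equation}\label{eq:y}
\tfrac12\le\sigma(y^2)\le2\quad(\sigma\in\QT(D_\omega)),\qquad\|\delta_k(y)\|_q\le\e_0\quad(k\in K).
\end{equation}
Let $\mu$ be a $(K,\e)$-weight with $\e<\min(\frac12,\e_0^2/8)$. Apply Remark \ref{rem:q} with $\Gamma=F'$ to obtain $p$, $N$, $w$ and $\Pi$. Put
\[
\varrho=\sum_{g\in F}\mu_g\alpha_g(p^{\otimes N}),\qquad E=\varrho^{1/2},\qquad v=wE.
\]
Then $\alpha_k(E)\in\mathcal I_N$ for $k\in K$. Let $\theta>0$ be the trace of $p^{\otimes N}$ in its copy of $\JS$, and let $\tau$ be any tracial state on $D_\omega$. Since $\JS$ has a unique trace, $\tau(\nu\alpha_g(p^{\otimes N}))=\theta\tau(\nu)$ for every positive central element $\nu$. Consequently
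\[
\tau(\alpha_k(\varrho))=\theta,\qquad\tau(|\delta_k(\varrho)|)\le\sum_g\tau\big(|(k\mu)_g-\mu_g|\,\alpha_g(p^{\otimes N})\big)\le\e\theta.
\]
The Powers--St\o rmer inequality gives $\|\delta_k(E)\|_{2,\tau}^2\le\e\theta$. By Lemma \ref{lem:fock} and \eqref{eq:leibniz},
\[
|\tau(v^*v)-\theta|\le\e\theta,\qquad\|\delta_k(v)\|_{2,\tau}\le2\sqrt{2\e\theta}.
\]
Moreover, $\Pi\alpha_k(v)=0$ and $\alpha_k(v)\Pi=\alpha_k(v)$, so $v$ and $\delta_k(v)$ are square-zero. Put $y_0=(v+v^*)/\sqrt{2\theta}$. Then each $\alpha_k(y_0)$ is odd for $\exp(\ii\pi\Pi)$, and
\[
|\tau(y_0^2)-1|\le\e,\qquad\tau(\delta_k(y_0)^2)\le8\e
\]
for every tracial state $\tau$. By Lemma \ref{lem:qt}(2) and (3), $y=T_L(y_0)$ proves the claim for large $L$.

\emph{Step 2.} Let $0<\eta<1$. Fix an odd continuous function $f\colon\R\to[-1,1]$ of compact support with $f=1$ on $[\eta,1/\eta]$. Approximate $f$ uniformly by a $*$-polynomial in $(t+\ii)^{-1}$. The resolvent identity and \eqref{eq:quasinorm} then provide $\e_0>0$ such that, for self-adjoint $T,T'$ of any norm,
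\[
\|T-T'\|_q\le\e_0\quad\Longrightarrow\quad\|f(T)-f(T')\|_q\le\eta.
\]
Take $y$ as in Step 1 for this $\e_0$, and put $T=T_L(y)$ and $u=f(T)$, with $L$ chosen below. Then $T$ and $u$ are odd for some unitary. By \eqref{eq:y} and Lemma \ref{lem:qt}(3), we have $\sigma(T^2)\le2$ for all $\sigma\in\QT(D_\omega)$, and $\|\delta_k(T)\|_q\le\e_0$. Hence $\|\delta_k(u)\|_q\le\eta$ for $k\in K$.

Choose $L$ so large that, for all $|t|\le1/\eta$, the element $\cos(tL^{-1/2}y)$ is positive and
\[
\sigma\big(\cos(tL^{-1/2}y)\big)\le1-\frac{t^2}{4L}+\frac{t^4\|y\|^4}{24L^2}\le1-\frac{t^2}{5L}\qquad(\sigma\in\QT(D_\omega)).
\]
By Lemma \ref{lem:qt}(1) and (3), $0\le\sigma(\exp(\ii tT))\le\exp(-t^2/5)$ for these $t$. The Fej\'er kernel
\[
\int_{-1/\eta}^{1/\eta}\eta(1-\eta|t|)\exp(\ii t\lambda)\,dt=\Big(\frac{\sin(\lambda/2\eta)}{\lambda/2\eta}\Big)^2
\]
is non-negative, and at least $\frac9{10}$ for $|\lambda|\le\eta$. So the spectral measure of $T$ with respect to $\sigma$ gives $[-\eta,\eta]$ mass at most $\frac{10}9\eta\sqrt{5\pi}\le5\eta$. It gives the complement of $[-1/\eta,1/\eta]$ mass at most $2\eta^2$. Therefore $\|1-u^2\|_q^2\le7\eta$.

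Since $K$ and $\eta$ were arbitrary, \eqref{eq:coordinates} and a diagonal argument produce an invariant self-adjoint unitary $u\in D^\omega$ which is odd for a unitary $W\in D^\omega$. Take $e=(1+u)/2$.
\end{proof}

\subsection{An invariant matrix algebra}

\begin{prop}\label{prop:mcduff}
There is a square-zero contraction $a\in(D_\omega)^G$ with $1-H(a)\in J_D$.
\end{prop}

\begin{proof}
If $\QT(D)=\emptyset$, take $a=0$. Otherwise we work first in the admissible algebra $D^\omega$, and $\sigma$ denotes an arbitrary quasitrace on it. Let $e$ and $W$ be as in Proposition \ref{prop:gamma}, and put $s=We$. Then $s_g^*s_g=e$ and $s_gs_g^*=1-e$ for all $g\in G$. So Lemma \ref{lem:fock} applies for any $K\ni1$ and $\e\in(0,1)$, and yields $N$ and $w$.

The invariant projection $E=e^{\otimes N}$ lies in $\mathcal I_N$. Since $\sigma(e)=\frac12$ for every $\sigma$, Lemma \ref{lem:qt}(1) gives $\sigma(E)=\theta:=2^{-N}$. The element $v=wE$ lies in $(1-E)D^\omega E$ by Lemma \ref{lem:fock}(1), and the other two parts of that lemma give
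\begin{equation}\label{eq:Hv}
|\sigma(H(v))-2\theta|\le2\e\theta,\qquad\sigma(H(\delta_k(v)))\le4\e\theta\quad(k\in K).
\end{equation}
Every $x\in(1-E)D^\omega E$ is square-zero and anticommutes with the invariant unitary $U=1-2E$. For such $x$ define
\[
c(x)=\frac1{\sqrt{2\theta L}}\sum_{i=1}^LU^{(1)}\cdots U^{(i-1)}x^{(i)}.
\]
This map is linear and equivariant. By Lemma \ref{lem:JW}, $c(x)^2=0$ and $H(c(x))=m_L(H(x))/2\theta$. Write $c=c(v)$ and $h=H(c)$. From \eqref{eq:Hv} and Lemma \ref{lem:qt}(1) we get
\[
\|\delta_k(c)\|_q^2\le2\e,\qquad\sigma(h)\geq1-\e,\qquad\sigma(h^2)\le(1+\e)^2+\frac{\|H(v)\|^2}{4\theta^2L}.
\]
Thus $\|h-1\|_q^2\le6\e$ for large $L$. The element $a_0=c\max(h,1)^{-1/2}$ is a square-zero contraction with $H(a_0)=\min(h,1)$, and $(a_0-c)^*(a_0-c)\le(h-1)^2$. By \eqref{eq:quasinorm}, both $\|1-H(a_0)\|_q$ and $\|\delta_k(a_0)\|_q$ are at most an absolute constant times $\sqrt\e$.

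Lifting to square-zero contractions in $D$, and using \eqref{eq:coordinates} and a diagonal argument, we obtain a square-zero contraction $a_1\in D_\omega$ such that $1-H(a_1)$ and all $\delta_g(a_1)$ lie in $J_D$. Let $C$ be the separable $G$-algebra generated by $a_1$. The ideal $C\cap J_D$ has an approximate unit which is quasicentral in $C$ and approximately invariant \cite[Lemma 1.4]{Kasparov}. Another diagonal argument gives an invariant positive contraction $j\in J_D$ that commutes with $a_1$ and satisfies $j\delta_g(a_1)=\delta_g(a_1)$ for all $g$. Then $a=(1-j)a_1$ is as required.
\end{proof}

\section{Main results}\label{sec:main}

We first solve a version of \eqref{eq:RW} in which only the square-zero element is invariant. One more application of Lemma \ref{lem:fock} then makes the other element invariant too.

\begin{proof}[Proof of Theorem \ref{thm:technical}]
Fix a continuous $\chi\colon[0,1]\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac78,1]$.

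\emph{Step 1.} We find a square-zero contraction $a\in(D_\omega)^G$ and a contraction $s\in D_\omega$ with
\begin{equation}\label{eq:half}
s^*s=\chi(H(a)),\qquad aa^*s=s.
\end{equation}
Lift the element of Proposition \ref{prop:mcduff} to square-zero contractions $b_n\in D$. By Proposition \ref{prop:full}, choose square-zero contractions $c_n\in D$ such that $(H(c_n)-\frac12)_+$ is full and $\|\delta_g(c_n)\|\to0$ for all $g$. With the notation of Lemma \ref{lem:join}, put
\[
a_n=b_n^{(1)}\star c_n^{(2)},\qquad M_n=\max\big(H(b_n)^{(1)},H(c_n)^{(2)}\big).
\]
By naturality, $a=(a_n)_n\in D_\omega$ is obtained by applying $\star$ to two invariant elements, so it is invariant.

For $\omega$-almost all $n$ we have $\|1-H(b_n)\|_q\le\frac1{10}$. Fix such an $n$, and let $\sigma\in\QT(D)$. The spectral measure of $M_n$ with respect to $\sigma$ gives $[0,\frac12]$ mass at most $\frac15$. Thus $x_n=1-H(a_n)=1-\psi(M_n)$ and $f_n=(M_n-\frac12)_+$ satisfy
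\[
d_\sigma(x_n)\le\tfrac15,\qquad d_\sigma(f_n)\geq\tfrac45.
\]
Moreover, $f_n$ is full, since it dominates $(H(c_n)^{(2)}-\frac12)_+$. As $H(a_n)f_n=f_n$, the element $f_n$ is the orthogonal sum of the Cuntz equivalent elements $y_n=a_na_n^*f_n$ and $a_n^*a_nf_n$. Therefore $y_n$ is full, $d_\sigma(y_n)\geq\frac25$, and $a_na_n^*y_n=y_n$. By \ref{Q:comp} there is an element of $\overline{y_nDx_n}$ whose absolute square is $\chi(1-x_n)$. These elements define the required $s$.

\emph{Step 2.} Since $a$ is invariant, every translate $s_g$ also satisfies \eqref{eq:half}. In particular $H(a)s_g=s_g$, and so
\[
s_gs_h=0,\qquad(H(a)-\tfrac78)_+s_g^*=0\qquad(g,h\in G).
\]
Given $K\ni1$ and $\e\in(0,1)$, apply Lemma \ref{lem:fock} in $D_\omega$ to obtain $N$ and $w$. Put
\[
b=a^{(1)}\star\dots\star a^{(N)},\qquad E=(1-H(b))^{1/2},\qquad v=wE.
\]
Both $b$ and $E$ are invariant. As a function of the elements $H(a)^{(i)}$, the element $E$ vanishes wherever one of them is at least $\frac12$. Hence $\chi(H(a))^{(i)}E=E$ for $i\le N$, which means that $E\in\mathcal I_N$. Lemma \ref{lem:fock} gives
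\[
\|v^*v-(1-H(b))\|\le\e,\qquad\|\delta_k(v)\|^2\le2\e\quad(k\in K).
\]

It also shows that $v$ is a finite sum of terms $x=s_g^ScE$ with $S\ne\emptyset$ and $c\in\mathcal C_N$. For $i\in S$ we have $(aa^*)^{(i)}x=x$ by \eqref{eq:half}. For $i\le N$ outside $S$, the element $(H(a)^{(i)}-\frac78)_+$ commutes with $s_g^S$, and it annihilates $cE$ by \eqref{eq:vacuum}. Lemma \ref{lem:join}(2) now yields $bb^*x=x$. Summing over the terms, $bb^*v=v$.

Thus \eqref{eq:RW} has approximately invariant approximate solutions in $D_\omega$, with arbitrary precision. A diagonal argument gives an exact solution in $(D_\omega)^G$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Theorem \ref{thm:technical} and Proposition \ref{prop:reduction} prove Theorem \ref{thm:A}, and also Theorem \ref{thm:B} for exact $G$. Suppose that $A$ is unital and non-zero and that $\alpha$ is amenable. After normalization, the maps $\rho\mapsto\big(\rho(\xi_n(g)^*\xi_n(g))\big)_{g\in G}$ show that $G$ acts amenably on the compact state space of $A$. So $G$ is exact \cite{Ozawa}, and the previous case applies.
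\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Cocycle conjugate actions have isomorphic (twisted) crossed products, and the crossed product of $A\otimes\JS$ by $\alpha\otimes\op{id}_\JS$ is the tensor product of that of $A$ with $\JS$. For finite $G$, the algebra $A^G$ is isomorphic to a hereditary subalgebra of $A\rtimes G$, and $\JS$-stability passes to hereditary subalgebras \cite[Corollary 3.1]{TW}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BH} B. Blackadar and D. Handelman, Dimension functions and traces on $C^*$-algebras, \emph{J. Funct. Anal.} 45 (1982).

\bibitem{DT} M. Dadarlat and A. S. Toms, $\JS$-stability and infinite tensor powers of $C^*$-algebras, \emph{Adv. Math.} 220 (2009).

\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, The cone of lower semicontinuous traces on a $C^*$-algebra, \emph{Amer. J. Math.} 133 (2011).

\bibitem{Gardella} E. Gardella, Equivariant $\JS$-stability for amenable actions, arXiv:2611.00995 (2026).

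\bibitem{GHV} E. Gardella, I. Hirshberg and A. Vaccaro, Strongly outer actions of amenable groups on $\JS$-stable nuclear $C^*$-algebras, \emph{J. Math. Pures Appl.} 162 (2022).

\bibitem{GL} E. Gardella and M. Lupini, Group amenability and actions on $\JS$-stable $C^*$-algebras, \emph{Adv. Math.} 389 (2021).

\bibitem{Haagerup} U. Haagerup, Quasitraces on exact $C^*$-algebras are traces, \emph{C. R. Math. Acad. Sci. Soc. R. Can.} 36 (2014).

\bibitem{HWZ} I. Hirshberg, W. Winter and J. Zacharias, Rokhlin dimension and $C^*$-dynamics, \emph{Comm. Math. Phys.} 335 (2015).

\bibitem{Kasparov} G. G. Kasparov, Equivariant $KK$-theory and the Novikov conjecture, \emph{Invent. Math.} 91 (1988).

\bibitem{Kirchberg} E. Kirchberg, Central sequences in $C^*$-algebras and strongly purely infinite algebras, in \emph{Operator Algebras: The Abel Symposium 2004}, Springer, 2006.

\bibitem{Loring} T. A. Loring, \emph{Lifting solutions to perturbing problems in $C^*$-algebras}, Fields Institute Monographs 8, Amer. Math. Soc., 1997.

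\bibitem{MS0} H. Matui and Y. Sato, Strict comparison and $\JS$-absorption of nuclear $C^*$-algebras, \emph{Acta Math.} 209 (2012).

\bibitem{MS1} H. Matui and Y. Sato, $\JS$-stability of crossed products by strongly outer actions, \emph{Comm. Math. Phys.} 314 (2012).

\bibitem{MS2} H. Matui and Y. Sato, $\JS$-stability of crossed products by strongly outer actions II, \emph{Amer. J. Math.} 136 (2014).

\bibitem{OAI} OpenAI, Equivariant Jiang--Su stability for amenable actions in the unital stably finite case, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{OAIqt} OpenAI, A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Ozawa} N. Ozawa, Amenable actions and exactness for discrete groups, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 330 (2000).

\bibitem{OS} N. Ozawa and Y. Suzuki, On characterizations of amenable $C^*$-dynamical systems and new examples, \emph{Selecta Math.} 27 (2021).

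\bibitem{Rordam} M. R\o rdam, The stable and the real rank of $\JS$-absorbing $C^*$-algebras, \emph{Internat. J. Math.} 15 (2004).

\bibitem{RW} M. R\o rdam and W. Winter, The Jiang--Su algebra revisited, \emph{J. Reine Angew. Math.} 642 (2010).

\bibitem{SzaboSSA} G. Szab\'o, Strongly self-absorbing $C^*$-dynamical systems, \emph{Trans. Amer. Math. Soc.} 370 (2018); corrigendum, \emph{ibid.} 373 (2020).

\bibitem{SzaboKP} G. Szab\'o, Equivariant Kirchberg--Phillips-type absorption for amenable group actions, \emph{Comm. Math. Phys.} 361 (2018).

\bibitem{SzaboSI} G. Szab\'o, Equivariant property (SI) revisited, \emph{Anal. PDE} 14 (2021).

\bibitem{SWMcDuff} G. Szab\'o and L. Wouters, Dynamical McDuff-type properties for group actions on von Neumann algebras, \emph{J. Inst. Math. Jussieu} 23 (2024).

\bibitem{SWGamma} G. Szab\'o and L. Wouters, Equivariant property Gamma and the tracial local-to-global principle for $C^*$-dynamics, \emph{Anal. PDE} 18 (2025).

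\bibitem{TW} A. S. Toms and W. Winter, Strongly self-absorbing $C^*$-algebras, \emph{Trans. Amer. Math. Soc.} 359 (2007).

\bibitem{Wouters} L. Wouters, Equivariant $\JS$-stability for single automorphisms on simple $C^*$-algebras with tractable trace simplices, arXiv:2105.04469 (2021).

\end{thebibliography}

\end{document}
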